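# Gelfond's problem on the sum of digits of polynomial values, in all integer and rational bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s$ be the sum-of-digits function in an integer base or in a rational base $a/b>1$, and let $P$ be a nonconstant integer-valued polynomial with positive leading coefficient. We prove that $s(P(n))$ is equidistributed modulo every $q$ coprime to $a-b$, with a power saving. The same holds when $n$ is restricted to primes. For $b=1$ this solves Gelfond's third problem (1968) in every degree and every base. For $b>1$ it answers questions of Morgenbesser, Steiner and Thuswaldner. We also prove that $s(P(n)) \bmod q$ is a normal sequence whenever $\deg P\ge2$.

## 1. Introduction

Fix coprime integers $a>b\ge1$ and put $\alpha=a/b$. By Akiyama, Frougny and Sakarovitch [1], every integer $n\ge0$ has a unique finite expansion
$$n=\frac1b\sum_{k\ge0}\varepsilon_k(n)\alpha^k,\qquad \varepsilon_k(n)\in\{0,\dots,a-1\}.$$
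For $b=1$ this is the usual expansion in base $a$. Let $s(n)=\sum_k\varepsilon_k(n)$. Then $s(n)\equiv bn \pmod{a-b}$, by (2.3) below. We set $s(n)=0$ for $n<0$. We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\mathbb Z$.

### Previous results

In integer bases, Gelfond [10] proved that $s$ is equidistributed in residue classes along arithmetic progressions. He asked for the same result along primes (his second problem) and along polynomials (his third problem). To my knowledge, the best previous results are the following.

* Mauduit and Rivat settled the cases of primes [14] and squares [13].
* Drmota, Mauduit and Rivat [6] treated polynomials of degree $d$ when the base is a prime that is large in terms of $d$ and does not divide the leading coefficient.
* Spiegelhofer [18] settled the case $P(n)=n^3$ in base $2$, modulo $2$.
* For a general base and degree $d\geq3$, only lower bounds were known. Improving on Dartyge and Tenenbaum [4], Stoll [19] showed that each class is attained by $\gg N^{4/(3d+1)}$ integers $n\le N$.
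* Drmota, Mauduit and Rivat [7] proved that the Thue–Morse sequence is normal along squares.
* Drmota and Rivat [9] treated squares of primes in sufficiently large prime bases. They conjectured a prime number theorem for primitive automatic sequences along every polynomial.

For $b>1$, Morgenbesser, Steiner and Thuswaldner [15] proved that digit patterns are equidistributed. In their Section 5 they asked for the distribution of $s(n)$, $s(p)$ and $s(n^2)$ in residue classes. Cassaigne, Espinoza, Rigo and Stipulanti [3] recently settled the case of $s(n)$ modulo $2$ in base $3/2$.

### New results

**Theorem 1.1.** *Let $P_1,\dots,P_R\in\mathbb Q[x]$ be integer-valued polynomials with the same degree $d\ge1$ and the same positive leading coefficient. Suppose that $P_j-P_1$ is nonconstant for $j\ge2$. For real $\theta_1,\dots,\theta_R$ put*
$$F(n)=e\Big(\sum_{j=1}^R\theta_j\,s(P_j(n))\Big),\qquad \eta=\|(a-b)\theta_1\|.$$
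*Then for all $N\ge2$ and $\xi\in\mathbb R$,*
$$\sum_{n\le N}F(n)e(\xi n)\ll N^{1-c\eta^2},\tag{1.1}$$
$$\sum_{n\le N}\Lambda(n)F(n)e(\xi n)\ll N^{1-c\eta^2}(\log N)^4 .\tag{1.2}$$
*The constant $c>0$ and the implied constants depend only on $a,b,P_1,\dots,P_R$.*

In the corollaries, $P$ is any nonconstant integer-valued polynomial with positive leading coefficient.

**Corollary 1.2.** *Let $q\ge2$ and $q_0=\gcd(q,a-b)$. There is $\delta>0$ such that for all $\ell\in\mathbb Z$,*
$$\#\{n\le N: s(P(n))\equiv \ell \bmod q\}=\frac{q_0}{q}\,\#\{n\le N: bP(n)\equiv\ell \bmod q_0\}+O(N^{1-\delta}).$$
*This remains true if $n$ is restricted on both sides to the primes, to a fixed residue class, or to both. In particular, if $q_0=1$, the main term is $N/q$ for integers and $\pi(N)/q$ for primes.*

**Corollary 1.3.** *If $\deg P\ge2$ and $\gcd(q,a-b)=1$, then the sequence $(s(P(n))\bmod q)_{n\ge1}$ is normal: each word of length $R$ occurs with frequency $q^{-R}$. In particular, the Thue–Morse sequence is normal along every such polynomial.*

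**Corollary 1.4.** *For irrational $\theta$, both $(\theta s(P(n)))_{n\geq1}$ and $(\theta s(P(p)))_{p\text{ prime}}$ are uniformly distributed modulo $1$.*

The exponent $c$ given by the proof is effective but extremely small.

### The method

We average over random grids $m+g_0x_0+\dots+g_Kx_K$ of bounded dimension. Almost all digit positions are divided into windows. The grid is built so that, in each window, the digits of the polynomial do not depend on one of the variables $x_i$. The Cauchy–Schwarz inequality then removes all these windows. One short window is kept, and it supplies the cancellation.

Removing digits by differencing goes back to Mauduit and Rivat [13, 14]. Spiegelhofer [17] showed how to remove arbitrarily many windows from a *linear* function; see also [8, 18].

The new step is Lemma 4.1, which makes this possible in every degree. Suppose that, as seen from one window, the polynomial has degree $\nu$ in $x_K$. We shrink the other variables drastically, cut the window into many short pieces, and substitute $x_K=w+\sum_l u_ly_l$, with one new variable for each piece. We choose $u_l$ so that the degree in $y_l$ drops to $\nu-1$ on the $l$-th piece. Mixed terms such as $y_l^\nu y_{l'}$ come from degree greater than $\nu$ in $x_K$, so they are already negligible. Hence the number of conditions on $u_l$ does not depend on the number of pieces, and the process can be completed. The induction is reminiscent of Birch's treatment of systems of forms [2].

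The conditions on $u_l$ have degree less than $d$. We can therefore control $u_l^d$ independently, and this protects the window that we want to keep.

Throughout, $\mathbb E$ denotes an average or an expectation, and $|x|$ is the maximum norm of a vector. Constants may depend on $a$ and $b$.

## 2. Digits and carries

Define a nondecreasing map $T:\mathbb Z\to\mathbb Z$ by $Tn=\lfloor bn/a\rfloor$, and put
$$\varepsilon_k(n)=bT^kn-aT^{k+1}n\in\{0,\dots,a-1\}.$$
For $n\ge0$ these are the digits above. For a finite set $J$ of positions and any $n\in\mathbb Z$, let $s_J(n)=\sum_{k\in J}\varepsilon_k(n)$. We have
$$T^k(n+a^lm)=T^kn+a^{l-k}b^km\qquad(0\le k\le l),\tag{2.1}$$
$$0\le n\alpha^{-k}-T^kn<\sum_{i\ge0}\alpha^{-i}\le a,\tag{2.2}$$
$$s_{[0,l)}(n)=bn-(a-b)\sum_{0<k<l}T^kn-aT^ln\qquad(l\geq1).\tag{2.3}$$
The first two follow by induction on $k$, and the third by summing the definition.

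By (2.1), $\varepsilon_k(n+a^km)\equiv\varepsilon_k(n)+b^{k+1}m \pmod a$. Hence the first $l$ digits give a bijection $\mathbb Z/a^l\mathbb Z\to\{0,\dots,a-1\}^l$. Likewise, the digits of $n$ in $[k,l)$ correspond bijectively to $T^kn \bmod a^{l-k}$.

For $j\ge1$ let
$$E_j=\{n\in\mathbb Z:\ T^j(n-2a)\ne T^j(n+2a)\}.$$
This set has period $a^j$. Over one period, the nonnegative integers $T^j(n+2a)-T^j(n-2a)$ sum to $4ab^j$. So $E_j$ has density at most $4a\alpha^{-j}$.

Fix an integer $r\ge1$, which serves as a margin for carries. A *window* is an interval of positions $J=[k,l)$ with specified endpoints $r\le k\le l\le\infty$, where $k$ is finite. Empty windows are allowed. For finite $l$ put
$$\gamma_J=\frac{b^{k-r}}{a^l},\qquad |n|_J=\operatorname{dist}\big(n\alpha^{r-k},\,a^{l-k+r}\mathbb Z\big)=a^{|J|+r}\|\gamma_Jn\|.$$
For $l=\infty$ put $|n|_J=|n|\alpha^{r-k}$.

The function $|\cdot|_J$ is even and satisfies the triangle inequality on $\mathbb Z$. For finite $J$ it vanishes on multiples of $a^l$. Also $|n|_{J'}\le|n|_J$ if $J'=[k',l')$ with $k\le k'\le l'\le l<\infty$, because $\alpha^{k-k'}a^{l-k+r}$ is a multiple of $a^{l'-k'+r}$.

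**Lemma 2.1.** *Let $J=[k,l)$ be a window. If $|n'-n|_J\le1$ and $T^{k-r}n\notin E_r$, then $n$ and $n'$ have the same digits in $J$.*

*Proof.* Let $l$ be finite. By (2.2), there are integers $m,i$ with $|i|\le2a$ and
$$T^{k-r}n'=T^{k-r}n+i+a^{l-k+r}m.$$
Applying $T^r$ gives $T^kn'=T^kn+a^{l-k}b^rm$, so $T^kn'\equiv T^kn\pmod{a^{l-k}}$. For $l=\infty$ the term containing $m$ is absent, and $T^kn'=T^kn$. ∎

The next lemma is the source of all cancellation. Its recursion is in the spirit of Konieczny's bound [12] for the Gowers norms of the Thue–Morse sequence.

**Lemma 2.2.** *For every $H\ge2$ there is $c_H>0$ with the following property. For each $r\geq1$ there is a union $\mathcal R$ of residue classes modulo $a^r$, of density $O_H(e^{-c_Hr})$, such that*
$$\mathbb E_{z \bmod a^W}\ e\Big(\sum_{i=1}^H\theta_i\,s_{[0,W)}(z+n_i)\Big)\ll_H \exp\big(-c_H\|(a-b)\theta_1\|^2r\big)$$
*whenever $W\ge r$, the $\theta_i$ are real, and the integers $n_i$ satisfy $n_i-n_1\notin\mathcal R$ for all $i\ge2$.*

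*Proof.* We may assume $n_1=0$. Put $\eta=\|(a-b)\theta_1\|$. Choose $j=j(H)$ with $4a\alpha^{-j}\le1/(4H)$, and put $l=j+2$ and $B=\lfloor r/l\rfloor$.

Call a position $k\in\{0,l,\dots,(B-1)l\}$ *clear for $n$* if $T^kn\notin E_j$. For $n$ uniform modulo $a^r$, these $B$ events are independent, since they depend on disjoint blocks of digits. Let $\mathcal R$ be the set of $n$ for which more than $B/(2H)$ positions are not clear. By Hoeffding's inequality its density is at most $\exp(-B/(8H^2))$. Under the hypothesis of the lemma, at least $B/2$ positions are clear for all of $n_2,\dots,n_H$.

For $0\leq k\leq W$ and $x\in\mathbb Z^H$ define
$$\Psi_k(x)=\mathbb E_{z\bmod a^{W-k}}\ e\Big(\sum_i\theta_is_{[0,W-k)}(z+x_i)\Big).$$
This is unchanged when the same integer is added to every $x_i$. Put
$$\mathcal S_k=\{(T^k(z+n_i)-T^kz)_i:z\in\mathbb Z\},\qquad \psi_k=\max_{x\in\mathcal S_k}|\Psi_k(x)|\le1 .$$
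We must bound $\psi_0$. By (2.1) and $\gcd(a,b)=1$, for $k+l\leq W$ and $x\in\mathcal S_k$ we have
$$\Psi_k(x)=\mathbb E_{z\bmod a^l}\,\chi(z),\qquad \chi(z)=e\Big(\sum_i\theta_is_{[0,l)}(z+x_i)\Big)\,\Psi_{k+l}\big((T^l(z+x_i))_i\big).$$
The vector $(T^l(z+x_i)-T^lz)_i$ lies in $\mathcal S_{k+l}$. Indeed, if $x$ arises from $z_0$, we can add a multiple of $a^k$ to $z_0$ so that $T^kz_0\equiv z\pmod{a^l}$, and this does not change $x$. Thus $|\chi|\le\psi_{k+l}$, and so $\psi_k\le\psi_{k+l}$.

Now let $k$ be clear for all of $n_2,\dots,n_H$. We have $x_1=0$, and (2.2) gives $-a<x_i-T^kn_i<2a$. Therefore $T^jx_i=T^j(x_i-1)$ for $i\ge2$.

The differences $T^un-T^u(n-1)$, for $u\ge1$, lie in $\{0,1\}$ and are nonincreasing in $u$. Let $\operatorname{car}(n)$ be their sum. If $\operatorname{car}(n)<l$, then $T^ln=T^l(n-1)$, and (2.3) gives
$$s_{[0,l)}(n)-s_{[0,l)}(n-1)=b-(a-b)\operatorname{car}(n).$$

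For $u\in\{j,j+1\}$ take $z_u=a^um$ with $b^{u+1}m\equiv-1\pmod a$. By (2.1) and $T(-1)=-1$, the first $u$ differences at $z_u$ equal $1$. The next one is $0$, because $b\leq a-1$. So $\operatorname{car}(z_u)=u$. Since $a^j\mid z_u$, we also have $\operatorname{car}(z_u+x_i)=\operatorname{car}(x_i)<j$ for $i\ge2$. Hence
$$\chi(z_u)=e\big(\varphi-(a-b)\theta_1u\big)\,\chi(z_u-1),$$
where $\varphi$ does not depend on $u$.

For one of the two values of $u$, this phase is at distance at least $\eta/2$ from $\mathbb Z$. Since $|1+e(y)|\le2-8\|y\|^2$, we obtain $\psi_k\le(1-2\eta^2a^{-l})\psi_{k+l}$. This gain occurs at least $B/2$ times, so $\psi_0\le\exp(-\eta^2a^{-l}B)$. ∎

## 3. Simultaneous approximation

Discrepancy is taken modulo $1$, with respect to products of arcs, and is normalized to be at most $1$. The following standard statement is the Erdős–Turán–Koksma inequality combined with the inverse form of Weyl's inequality [11, Proposition 4.3].

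**Lemma 3.1.** *For all $d,R$ there is $C$ such that the following holds. Let $f_1,\dots,f_R$ be real polynomials of degree at most $d$, let $U\geq1$ be an integer, and let $Z\ge2$. Suppose that $(f_1(u),\dots,f_R(u))_{1\le u\le U}$ has discrepancy at least $1/Z$. Then there is $h\in\mathbb Z^R$ with $0<|h|\le Z^C$ such that, for $1\le i\le d$, the coefficient of $u^i$ in $\sum h_jf_j(u)$ is within $Z^CU^{-i}$ of an integer.*

We record three consequences, in which $c=c(d)>0$.

**(W1)** Let $f$ have degree $d'\in[1,d]$ and leading coefficient $\zeta$, where $YU^{-d'}\le|\zeta|\le1/Y$. Then $f$ has discrepancy $O(Y^{-c})$ on any $U$ consecutive integers. To see this, take $Z^C=Y/2$ in Lemma 3.1, so that $\|h\zeta\|=|h\zeta|>Z^CU^{-d'}$.

**(W2)** Let $X$ be large and $\|\zeta-\sqrt2\|\le1/X$. Since $\|h\sqrt2\|\ge1/(4|h|)$, we have $\|h\zeta\|>X^{-1/4}$ for $1\le|h|\le X^{1/5}$. Hence a polynomial of degree $d$ with leading coefficient $\zeta$ has discrepancy $O(X^{-c})$ on $[1,X]$.

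**(W3)** Suppose a finite real sequence $(a^{-r}f(n))$ has discrepancy $O(a^{-r})$. Then any integer sequence of the form $f(n)+O(1)$ lies in a given class modulo $a^r$ with frequency $O(a^{-r})$.

The next lemma is a variant of the classical results on simultaneous small fractional parts (see [16]), with one additional coordinate prescribed. When $\nu<d$, it makes no assumption on the $\gamma_j$.

**Lemma 3.2.** *For $d\ge1$ and $R\ge0$ there is $C=C(d,R)\geq1$ with the following property. Let $1\le\nu\le d$, $Z\ge2$, $U>0$ and $\beta,\gamma_1,\dots,\gamma_R\in\mathbb R$. Assume that for all $h=(h_0,\dots,h_R)\in\mathbb Z^{R+1}$ with $h_0\ne0$ and $|h|\le Z^C$,*
$$\begin{cases}\|h_0\beta\|>Z^C/U&\text{if }\nu<d,\\ \|h_0\beta+\sum_{j\geq1}h_j\gamma_j\|>Z^C/U&\text{if }\nu=d.\end{cases}\tag{3.1}$$
*Then for every real target $\varphi$ there is an integer $1\le u\le U$ with*
$$\|\beta u^d-\varphi\|\le1/Z,\qquad \|\gamma_ju^\nu\|\le1/Z\quad(1\le j\le R).$$

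*Proof.* We use induction on $R$. Note that (3.1) forces $U>2Z^C$.

Suppose there is no such $u$. Then the points $(\beta u^d,\gamma_1u^\nu,\dots,\gamma_Ru^\nu)$, $1\leq u\leq U$, miss a box of volume at least $Z^{-R-1}$. Apply Lemma 3.1. With $Z_1=Z^{C_1}$ and $C_1=C_1(d,R)$, we obtain $0<|h|\le Z_1$ such that, for each $i\geq1$, the coefficient of $u^i$ in $h_0\beta u^d+\sum h_j\gamma_ju^\nu$ is within $Z_1U^{-i}$ of an integer.

If $C\ge C_1$, the case $i=d$ and (3.1) force $h_0=0$. For $R=0$ this is a contradiction. For $R\ge1$, after reordering and a change of sign, we have
$$h_R>0,\qquad \Big\|\sum_{j=1}^Rh_j\gamma_j\Big\|\le Z_1U^{-\nu}.$$

Put $Z_2=RZZ_1^d$. Apply the induction hypothesis to $h_R^d\beta,\gamma_1,\dots,\gamma_{R-1}$, with $Z_2$ and $U/Z_2$ in place of $Z$ and $U$. Its assumption follows from (3.1) once $C$ is so large that $Z^C\ge Z_1^dZ_2^{C(d,R-1)+1}$. Let $v\le U/Z_2$ be the resulting integer, and set $u=h_Rv\le U$.

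Then $\|\beta u^d-\varphi\|\le1/Z_2$, and $\|\gamma_ju^\nu\|\le Z_1^\nu/Z_2\le1/Z$ for $j<R$. Finally,
$$\|\gamma_Ru^\nu\|\le Z_1^{\nu-1}\|h_R\gamma_Rv^\nu\|\le Z_1^{\nu-1}\Big(Z_1\Big(\frac vU\Big)^\nu+(R-1)\frac{Z_1}{Z_2}\Big)\le\frac1Z .$$
This contradicts our supposition. ∎

## 4. Lowering the degree on each window

Fix positive integers $d,D,r$, a real number $\beta_0$, and a finite interval $\mathcal M\subset\mathbb Z$.

A *label* is a triple $(Q,J,\nu)$. Here $Q$ is an integer-valued polynomial of degree $d$ with $DQ\in\mathbb Z[x]$, $J$ is a finite window, and $0\le\nu<d$.

Consider a random vector $(m,g_0,\dots,g_K)$ taking finitely many values, where $m\in\mathbb Z$ and the *directions* $g_i$ are positive multiples of $D$. Write
$$m(x)=m+\sum_{i=0}^Kg_ix_i.$$
For each $Q$ as above, $Q(m(x))$ is a polynomial in $x_0,\dots,x_K$ with integer coefficients.

We call this random vector a *grid of size $X$* with labels $(Q^{[i]},J_i,\nu_i)_{1\le i\le K}$ if the following three conditions hold. The last two are required for every outcome.

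* **(G1)** For each fixed $x\in\mathbb Z^{K+1}$ with $|x|\le X$, the law of $m(x)$ is within $X^{-1/2}$ of the uniform law on $\mathcal M$ in total variation.
* **(G2)** For $1\le i\le K$, if $\mathfrak c$ is the coefficient in $Q^{[i]}(m(x))$ of a monomial whose degree in $x_i$ exceeds $\nu_i$, then $|\mathfrak c|_{J_i}\le X^{-2d}$.
* **(G3)** For $1\le i\le K$, we have $\|\beta_0g_i^d-\sqrt2\|\le1/X$.

The direction $g_0$ has no label. A second grid, defined on an extension of the probability space, *refines* the first if:

* it has the same $g_0$;
* its directions lie in $\sum_i\mathbb Zg_i$, and its base point lies in $m+\sum_i\mathbb Zg_i$;
* the product of its size and its largest direction is at most $X\max_i g_i$.

**Lemma 4.1.** *For each $K$ there is $\kappa=\kappa(d,K)\in(0,1/4]$ with the following property. Let $S\ge1$, let $X$ be an integer that is large in terms of $d,K,S$, and put $Y=\lfloor X^\kappa\rfloor$. Assume $a^r\le Y$.*

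*Take a grid of size $X$ with $K$ labels, one of which is $(Q,J,\nu)$ with $\nu\ge1$. Cut $J$ into consecutive windows $J^1,\dots,J^S$ with $a^{|J^l|}\le Y$. Then the grid has a refinement of size $Y$ in which this label is replaced by the $S$ labels $(Q,J^l,\nu-1)$, and the other labels are unchanged.*

It is essential that $\kappa$ does not depend on $S$.

*Proof.* We may assume that the label belongs to $x_K$. Let $C=C(d,(d+1)^K)$ be as in Lemma 3.2, and put $Z=Y^{5d+2}$. Choose $\kappa$ so that $Z^C\le X^{1/5}$.

*Construction.* Fix an outcome of the grid. Let $\mathcal C$ be the list of coefficients of $Q(m(x))$ at the monomials of degree exactly $\nu$ in $x_K$. It has at most $(d+1)^K$ entries.

For each $l$, apply Lemma 3.2 with $U=X^{1/2}$, $\beta=\beta_0g_K^d$, and the frequencies $\gamma_{J^l}\mathfrak c$ for $\mathfrak c\in\mathcal C$, padded with zeros if necessary. Since $\nu<d$, condition (3.1) follows from (G3) and (W2). We obtain $1\le u_l\le X^{1/2}$ with
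$$\|\beta_0(u_lg_K)^d-\sqrt2\|\le\frac1Z,\qquad |\mathfrak c\,u_l^\nu|_{J^l}\le\frac{Y^2}Z=Y^{-5d}\quad(\mathfrak c\in\mathcal C).\tag{4.1}$$
Take the least such $u_l$, so that it is a function of the old grid.

Choose integers $w_0,\dots,w_{K-1}$ uniformly in $[1,Y^2]$ and $w_K$ uniformly in $[1,X]$, independently of each other and of the old grid. The new grid has base point $m(w)$ and directions
$$g_0,\dots,g_{K-1},\ u_1g_K,\dots,u_Sg_K.$$
In other words, we substitute
$$x_i=w_i+y_i\quad(0\leq i<K),\qquad x_K=w_K+\sum_{l=1}^Su_ly_{K,l}.\tag{4.2}$$
The refinement conditions are clear, and (G3) follows from (4.1).

*Verification of (G1).* Fix $y$ with $|y|\le Y$, and condition on the old grid. The vector $x$ in (4.2) is then a translate of $w$, and the total variation distance between their laws is at most $K/Y+SYX^{-1/2}$. On the other hand, $w$ is independent of the old grid and $|w|\le X$. So the unconditional law of $m(w)$ is within $X^{-1/2}$ of uniform. The sum of these errors is at most $Y^{-1/2}$.

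*Verification of (G2).* Under (4.2), each new coefficient is an integer combination of $O_{d,K}(1)$ old coefficients, with multipliers $O_d(X^d)$.

For $1\le i<K$, a new monomial of degree greater than $\nu_i$ in $y_i$ comes only from old monomials of degree greater than $\nu_i$ in $x_i$. Its coefficient therefore has $|\cdot|_{J_i}\ll X^{d}X^{-2d}=X^{-d}$.

Now consider, for the polynomial $Q$, a new monomial of degree at least $\nu$ in $y_{K,l}$. Its coefficient has two kinds of contributions.

1. Old monomials of degree greater than $\nu$ in $x_K$ contribute $O(X^{-d})$ in $|\cdot|_J$, and hence in $|\cdot|_{J^l}$.
2. An old term $\mathfrak c\,x_K^\nu\prod_{i<K}x_i^{e_i}$ contributes only through
$$\mathfrak c\,u_l^\nu\, y_{K,l}^\nu\prod_{i<K}(w_i+y_i)^{e_i}.$$
Its contribution is $\mathfrak cu_l^\nu$ times an integer of size $O(Y^{2d})$. By (4.1), this is $O(Y^{-3d})$ in $|\cdot|_{J^l}$.

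In every case the total is at most $Y^{-2d}$ for large $X$. ∎

**Proposition 4.2.** *Given $d$ and $K_0\geq1$, there are $K\geq1$ and $\kappa>0$, depending only on $d$ and $K_0$, with the following property. Let $X_0$ be a large integer and assume $a^r\le X_0^\kappa$. Take a grid of size $X_0$ with $K_0$ labels $(Q,J,d-1)$, each satisfying $a^{|J|}\le X_0$.*

*Then the grid has a refinement of integer size $X\in[X_0^\kappa,X_0]$ with exactly $K$ labels. These labels are obtained by cutting each original $J$ into consecutive windows $J'$ and replacing $(Q,J,d-1)$ by the labels $(Q,J',0)$.*

*Proof.* Apply Lemma 4.1 in turn to each label with $\nu=d-1$, then to each label with $\nu=d-2$, and so on down to $\nu=1$.

Suppose that before some step there are $K'$ labels and the size is at least $X_0^{\kappa'}$. Put $\kappa''=\kappa'\kappa(d,K')/2$. The next size is at least $X_0^{\kappa''}$, and $S=\lceil2/\kappa''\rceil$ pieces suffice. After the step there are $K'+S-1$ labels.

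This recursion for $(K',\kappa')$ starts at $(K_0,1)$ and involves only $d$ and $K_0$. Each of the $d-1$ rounds has finitely many steps, so the process ends. Let $(K,\kappa)$ be the final pair. The assumption $a^r\le X_0^\kappa$ ensures that Lemma 4.1 applies at every step. ∎

## 5. The main estimate

Keep the notation of Theorem 1.1. Let $A$ be the common leading coefficient, and fix $D\geq1$ with $DP_j\in\mathbb Z[x]$ for all $j$. Constants may now depend on the $P_j$. Define $G$ in the same way as $F$, with arbitrary real numbers $\theta_j'$ in place of the $\theta_j$.

**Proposition 5.1.** *Let $0<\sigma\le1/4$. There is $\delta\in(0,1/4]$ such that, for every large integer $N$, there is a set $\mathcal B\subset[1,N]$ of at most $N^{1-\delta}$ integers with the following property.*

*Let $V$ and $v'$ be integers with $N^\sigma\le V\le N^{1-\sigma}$ and $1\le v'\le2V$. Then for all but at most $VN^{-\delta}$ integers $v\in(V,2V]$ we have*
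$$\mathbb E_{m\in\mathcal M}\,F(vm+n_0)\,G(v'm+n_0)\,e(\xi m)\ll N^{-\delta\eta^2}+\rho^\delta.\tag{5.1}$$
*This holds for all $n_0\in\mathbb Z$, all $\xi\in\mathbb R$, and every interval $\mathcal M$ of at least $N^\sigma$ integers on which $vm+n_0$ and $v'm+n_0$ lie in $[1,N]$. Here $\rho$ is the proportion of $m\in\mathcal M$ for which one of these two numbers lies in $\mathcal B$.*

*The constants, the set $\mathcal B$ and the exceptional $v$ do not depend on the $\theta_j$ or the $\theta_j'$.*

The proof occupies the rest of this section.

### 5.1. Parameters

Choose positive constants $c_1,c_2,c_3,c_4$ in this order. Each is sufficiently small in terms of the fixed data, $\sigma$, and its predecessors. Put
$$t=\lfloor c_1\log N\rfloor,\quad \mu=2\lfloor c_2\log N\rfloor,\quad\lambda=\lfloor c_3\log N\rfloor,\quad X_0=\lfloor N^{c_4}\rfloor,$$
$$k_2=t+\mu,\quad k_0=k_2-\lambda,\quad k_1=k_2-2\lambda,\quad k_3=\lceil(d-\sigma/2)\log_\alpha N\rceil.$$
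Thus $t<k_1<k_0<k_2<k_3$.

Cut each of the three intervals $[t,k_1)$, $[k_2,k_3)$ and $[t,k_3)$ into $S_0$ consecutive *pieces* $J$ with $a^{|J|}\le X_0$. Here $S_0$ is independent of $N$. Let $K$ and $\kappa$ be given by Proposition 4.2 for $K_0=3RS_0$.

Since $K$ and $\kappa$ do not depend on $r$, we may now choose $c_5$ and then $c_6$, each sufficiently small in terms of everything before it. Put
$$W=\lfloor c_5\log N\rfloor,\qquad r=\lfloor c_6\log N\rfloor,\qquad\beta=\alpha^{-k_0}a^{-r}.$$
In particular, $r\le W\le\lambda$ and
$$a^{3t}\le N^{\sigma/4},\qquad X_0\le\tfrac12a^\lambda,\qquad 2a^W\le X_0^\kappa,\qquad a^r\alpha^{r-W}\le\tfrac12.\tag{5.2}$$
The window that we keep is $[k_0,k_0+W)$.

Let $\mathcal R$ be the set from Lemma 2.2 for $H=2^{K+1}R$. Fix a prime $p_0\mid a$. With the constants of Lemma 3.2, put
$$Z_0=X_0^{2d+2},\quad H_0=Z_0^{C(d,1)},\qquad Z_1=2a^{4\lambda},\quad H_1=Z_1^{C(1,R-1)}.$$

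### 5.2. The set $\mathcal B$

Let $\mathcal B$ consist of the integers $n\in[1,N]$ that satisfy at least one of the following conditions.

* **(B1)** For some $j$, either $P_j(n)<0$, or $T^{k-r}P_j(n)\in E_r$ for some $k\in[t,k_3]$.
* **(B2)** For some $h\in\mathbb Z^R$ with $h_1\ne0$ and $|h|\le H_1$, the number $p_0^{\mu/2}$ divides
$$L_h(n)=h_1DP_1'(n)+\sum_{j\ge2}h_jD(P_j'-P_1')(n).$$
* **(B3)** $T^{k_0}P_j(n)-T^{k_0}P_1(n)\in\mathcal R$ for some $j\ge2$.

We bound the proportion of $n\leq N$ satisfying each condition.

For (B1), the polynomial $\alpha^{r-k}a^{-r}P_j$ has leading coefficient between $\alpha^{t/2}N^{-d}$ and $\alpha^{-t/2}$. By (W1), its discrepancy on $[1,N]$ is $O(a^{-r})$. By (2.2) and (W3), the proportion is $O(\alpha^{-r}\log N)$.

For (B2), the polynomial $L_h$ has degree $d-1$ and leading coefficient $h_1DdA$. This is a nonzero integer of absolute value at most $p_0^{\mu/4}$. If $d=1$, then (B2) never holds. If $d\ge2$, apply (W1) to $p_0^{-\mu/2}L_h$ and sum over $h$. The proportion is $O(H_1^Rp_0^{-c\mu/4})$, where $c=c(d)$. This is at most a fixed negative power of $N$, since $c_3$ is small compared with $c_2$.

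For (B3), the polynomial $\beta(P_j-P_1)$ is nonconstant. Its leading coefficient has absolute value between $\alpha^{t/2}/N$ and $\alpha^{-t/2}$. By (W1), (2.2) and (W3), the proportion is $O(e^{-c_Hr})$.

Hence $|\mathcal B|\le N^{1-\delta}$ for small enough $\delta$.

### 5.3. The exceptional $v$ and the first directions

Put
$$Q_j(m)=P_j(vm+n_0),\qquad \widetilde Q_j(m)=P_j(v'm+n_0),\qquad g=Da^\mu,\qquad \beta_0=\beta Av^d.$$
Pair each $Q_j$ with every piece of $[t,k_1)$ and of $[k_2,k_3)$. Pair each $\widetilde Q_j$ with every piece of $[t,k_3)$. This gives $K_0$ pairs $(Q,J)$. Let $A_Q$ be the leading coefficient of $Q$, which is $Av^d$ or $Av'^d$.

Call $v$ *exceptional* if $p_0^{\mu/2}\mid v$, or if
$$\big\|g^d(h_0\beta_0+h_1\gamma_JA_Q)\big\|\le H_0a^{-\mu}\tag{5.3}$$
for some pair $(Q,J)$ and some integers with $h_0\neq0$ and $|h_0|,|h_1|\le H_0$. This condition does not involve $n_0$ or $\mathcal M$.

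With $v'$ fixed, the expression inside the norm in (5.3) has the form $\zeta v^d+\text{constant}$, where
$$\zeta=Ag^d(h_0\beta+h_1\gamma_J)\ \ \text{ for }Q=Q_j,\qquad \zeta=Ag^dh_0\beta\ \ \text{ for }Q=\widetilde Q_j.$$
Let $k$ be the left endpoint of $J$. Both $\beta\alpha^{k_0}$ and $\gamma_J\alpha^k$ lie in $[X_0^{-2},1]$. For $Q=Q_j$ we have $|k-k_0|\ge\lambda$. So one of $\beta,\gamma_J$ exceeds the other by a factor of at least $\alpha^\lambda X_0^{-2}\ge2H_0$, and therefore $|h_0\beta+h_1\gamma_J|\ge\beta/2$. In both cases,
$$\alpha^{t/2}V^{-1}\le\beta/2\le|\zeta|\le2Ag^dH_0\alpha^{-t}\le\alpha^{-t/2}.$$
By (W1), the proportion of exceptional $v\in(V,2V]$ is
$$\ll p_0^{-\mu/2}+H_0^2\big(H_0a^{-\mu}+\alpha^{-ct/2}\big).$$
This is at most $N^{-\delta}$ for small enough $\delta$.

From now on $v$ is not exceptional. For the $i$-th pair $(Q,J)$, apply Lemma 3.2 with $\nu=d$, $Z=Z_0$, $U=a^\mu$ and the two frequencies $\beta_0g^d$ and $\gamma_JA_Qg^d$. We obtain a multiple $g_i$ of $g$ such that
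$$0<g_i\le Da^{2\mu},\qquad\|\beta_0g_i^d-\sqrt2\|\le1/X_0,\qquad|A_Qg_i^d|_J\le X_0^{-2d}.\tag{5.4}$$

### 5.4. A direction that acts by translation

The positions $J_0=[k_1,k_2)$ surrounding $k_0$ need separate treatment. Choose $\bar b$ with $b\bar b\equiv1\pmod{a^\lambda}$ and put $\tau=(a\bar b)^{k_0}$. Then
$$a^{k_0}\mid\tau,\qquad\tau\alpha^{-k_0}\equiv1\pmod{a^\lambda}.\tag{5.5}$$

Call an integer $m$ *regular* if there is an integer $u\in[1,a^{2\mu}]$ with
$$|a^tu\,DQ_j'(m)-\tau|_{J_0}\le a^{-\lambda}\qquad(1\le j\le R).\tag{5.6}$$
Put $\Delta(m)=Da^tu$ for the least such $u$. If $m$ is not regular, put $\Delta(m)=Da^t$. Since $k_2=t+\mu$, both regularity and $\Delta(m)$ depend only on $m\bmod a^\mu$.

Call $m$ *good* if $m\in\mathcal M$ and neither $vm+n_0$ nor $v'm+n_0$ lies in $\mathcal B$. We claim that every good $m$ is regular.

Apply Lemma 3.2 with both degrees equal to $1$, and with $Z=Z_1$ and $U=a^{2\mu}$. The distinguished frequency is $\gamma_{J_0}a^tDQ_1'(m)$, with target $\gamma_{J_0}\tau$. The other frequencies are $\gamma_{J_0}a^tD(Q_j'-Q_1')(m)$ for $j\geq2$. The combinations appearing in (3.1) are
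$$b^{k_1-r}\,v\,L_h(vm+n_0)/a^\mu.$$
They are not integers, because $p_0\nmid b$ and neither $v$ nor $L_h(vm+n_0)$ is divisible by $p_0^{\mu/2}$. Their distance from $\mathbb Z$ is therefore at least $a^{-\mu}>H_1a^{-2\mu}$. So the lemma gives $u$ for which the left side of (5.6) is at most $2a^{2\lambda+r}/Z_1\le a^{-\lambda}$. This proves the claim.

For regular $m$ and $y\in\mathbb Z$, Taylor's formula gives
$$Q_j(m+\Delta(m)y)-Q_j(m)\equiv y\,a^tu\,DQ_j'(m)\pmod{a^{2t}}.$$
Since $2t\ge k_2$, it follows from (5.2) and (5.6) that
$$\big|Q_j(m+\Delta(m)y)-Q_j(m)-\tau y\big|_{J_0}\le\tfrac12\qquad(m\text{ regular},\ |y|\le X_0).\tag{5.7}$$

### 5.5. The grid

Take $m$ uniform in $\mathcal M$, put $g_0=\Delta(m)$, and take $g_1,\dots,g_{K_0}$ from (5.4). All directions are multiples of $g$, and $X_0\max_i g_i\le N^{\sigma/4}$. We check that this is a grid of size $X_0$ with labels $(Q,J,d-1)$.

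Conditions (G2) and (G3) follow from (5.4), since $x_i^d$ is the only monomial of degree greater than $d-1$ in $x_i$.

For (G1), fix $x$ with $|x|\leq X_0$. The map $m\mapsto m(x)$ preserves each residue class modulo $a^\mu$ and acts on it as a translation. So it is injective, and it moves each point by $O(N^{\sigma/4})$. The total variation distance in (G1) is therefore $O(N^{-3\sigma/4})$, which is at most $X_0^{-1/2}$.

Now apply Proposition 4.2. From here on, $m(x)=m+\sum_{i=0}^Kg_ix_i$ denotes the refined grid, $X\geq X_0^\kappa$ is its size, and $(Q^{[i]},J_i,0)$ are its labels. It has the following properties.

* All its points are congruent to the original base point modulo $a^\mu$. Hence $g_0=\Delta(m(x))$ for every $x$, and if one point is regular then all are.
* We have $X\max_i g_i\le N^{\sigma/4}$.
* For each fixed $x$ with $|x|\le X$, the point $m(x)$ is good with probability at least $1-\rho-X^{-1/2}$.

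### 5.6. Removing all windows but one

Choose the following integers uniformly, independently of each other and of the grid:
$$z\in[1,a^W],\qquad y_0^0,y_0^1\in[1,a^r],\qquad y_i^0,y_i^1\in[1,X]\quad(1\le i\le K).$$
For $\omega=(\omega_0,\dots,\omega_K)\in\{0,1\}^{K+1}$ put $\operatorname{sgn}\omega=(-1)^{\sum\omega_i}$ and
$$m_\omega^*=m(0,y_1^{\omega_1},\dots,y_K^{\omega_K}),\qquad m_\omega=m_\omega^*+g_0(z+y_0^{\omega_0}).$$

Let $\phi(m)$ be the function averaged in (5.1). It is defined on all of $\mathbb Z$ and has modulus $1$. By (G1),
$$\mathbb E_{\mathcal M}\,\phi=\mathbb E\,\phi(m_{\mathbf 0})+O(X^{-1/2}).$$
Fix the grid and $z$, and apply Cauchy–Schwarz once in each of the $K+1$ variables $y_i^0$. Then average over the grid and $z$ using Jensen's inequality. This gives
$$|\mathbb E\,\phi(m_{\mathbf 0})|^{2^{K+1}}\le\mathbb E\prod_\omega\phi(m_\omega)^{\operatorname{sgn}\omega}.\tag{5.8}$$
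The factors $e(\xi m_\omega)$ cancel, because $K\ge1$.

With probability $1-O(\rho+X^{-1/2})$, all the points $m_\omega$ are good. Assume that they are. By (B1), the values $Q(m_\omega)$ are nonnegative for each of our $2R$ polynomials $Q$. They also satisfy the condition $T^{k-r}Q(m_\omega)\notin E_r$ of Lemma 2.1 for every $k\in[t,k_3]$.

For a polynomial $Q$ and a range of positions $J$, the sum $\sum_\omega(\operatorname{sgn}\omega)\,s_J(Q(m_\omega))$ vanishes if there is an index $i$ such that flipping $\omega_i$ never changes the digits of $Q(m_\omega)$ in $J$. Such an index exists in each of the following cases.

1. **Any $Q$, and $J=[0,t)$.** Take $i=0$. Since $Da^t\mid g_0$, the value of $Q$ is unchanged modulo $a^t$.

2. **Any $Q$, and $J=[k_3,\infty)$.** Take any $i$. The value changes by $O(N^{d-1}VN^{\sigma/4})=O(N^{d-3\sigma/4})$. This is at most $\alpha^{k_3-r}$, so Lemma 2.1 applies.

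3. **$(Q,J)=(Q^{[i]},J_i)$ with $1\le i\le K$.** Flipping $\omega_i$ affects only the monomials containing $x_i$. By (G2), the change has $|\cdot|_{J_i}\ll X^dX^{-2d}$, so Lemma 2.1 applies.

4. **$Q=Q_j$, and $J=[k_1,k_0)$ or $J=[k_0+W,k_2)$.** Take $i=0$. By (5.5), $|\tau|_J=0$ for the first window and $|\tau|_J\le\alpha^{r-W}$ for the second. By (5.7) and (5.2), the change has $|\cdot|_J\le\frac12+a^r|\tau|_J\le1$, so Lemma 2.1 applies.

These cases remove all digits of the $\widetilde Q_j$, and all digits of the $Q_j$ outside $[k_0,k_0+W)$.

In this last window, (5.7) and Lemma 2.1 show that $Q_j(m_\omega)$ has the same digits as $Q_j(m_\omega^*)+\tau(z+y_0^{\omega_0})$. Put
$$n_{\omega,j}=T^{k_0}Q_j(m_\omega^*)+y_0^{\omega_0}.$$
By (2.1) and (5.5), those digits are the first $W$ digits of $z+n_{\omega,j}$. Thus the right side of (5.8) equals
$$\mathbb E\ e\Big(\sum_{\omega,j}(\operatorname{sgn}\omega)\,\theta_j\,s_{[0,W)}(z+n_{\omega,j})\Big)+O(\rho+X^{-1/2}).\tag{5.9}$$
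The expectation in (5.9) is over the whole probability space, with no goodness condition. The variable $z$ is uniform modulo $a^W$ and independent of the family $(n_{\omega,j})$.

### 5.7. Cancellation in the remaining window

We apply Lemma 2.2 with $(\mathbf 0,1)$ as the distinguished index. For each $(\omega,j)\ne(\mathbf 0,1)$ we must bound the probability that $n_{\omega,j}-n_{\mathbf 0,1}\in\mathcal R$.

* Suppose $\omega_0=1$. The variable $y_0^1$ makes the difference uniform modulo $a^r$. The probability is $O(e^{-c_Hr})$.

* Suppose $\omega_i=1$ for some $i\ge1$. Condition on everything except $y_i^0$. Then $n_{\omega,j}$ is fixed, while $\beta Q_1(m_{\mathbf 0}^*)$ is a polynomial of degree $d$ in $y_i^0$ with leading coefficient $\beta_0g_i^d$. By (G3) and (W2), its discrepancy is $O(X^{-c})=O(a^{-r})$. By (2.2) and (W3), the probability is $O(e^{-c_Hr})$.

* Suppose $\omega=\mathbf 0$ and $j\ge2$. By (B3), the event implies that $m_{\mathbf 0}^*$ is not good. The probability is at most $\rho+X^{-1/2}$.

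Outside these events, Lemma 2.2 bounds the average over $z$ in (5.9). We conclude that
$$|\mathbb E_{\mathcal M}\,\phi|^{2^{K+1}}\ll e^{-c_H\eta^2r}+e^{-c_Hr}+X^{-1/2}+\rho.$$
Since $r\gg\log N$ and $\log X\gg\log N$, this proves (5.1) for small enough $\delta$. ∎

## 6. Proofs of the main results

### Sums over multiples, and the proof of (1.1)

We show that there is $\delta_1\in(0,1/4]$ such that, uniformly in $\xi$,
$$\sum_{n\le N,\ u\mid n}F(n)e(\xi n)\ll\frac{N^{1-\delta_1\eta^2}}u\qquad(1\le u\le N^{\delta_1}).\tag{6.1}$$
The case $u=1$ is (1.1).

We may assume that $N$ is a large integer. Use Proposition 5.1 with $\sigma=1/4$, $G=1$ and $V=v'=\lfloor N^{1/2}\rfloor$. If $u\le N^{\delta/2}$, then $(V,2V]$ contains more than $VN^{-\delta}$ multiples of $u$. So one of them, say $v$, is not exceptional.

Take $\mathcal M=\{0,\dots,\lfloor N/v\rfloor-1\}$, and let $n_0$ run through $u,2u,\dots,v$. The numbers $vm+n_0$ cover the multiples of $u$ in $[1,N]$ exactly once, with at most $v/u$ omissions. The numbers $v'm+n_0$ lie in $[1,N]$ and take each value at most twice.

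Hence the mean of $\rho$ over $n_0$ is $O(u|\mathcal B|/N)=O(N^{-\delta/2})$. Summing (5.1) over $n_0$, with $\xi v$ in place of $\xi$, and using the concavity of $\rho\mapsto\rho^\delta$, we obtain (6.1).

### Proof of (1.2)

Put $f(n)=F(n)e(\xi n)$ and $U=\lfloor N^{\delta_1/4}\rfloor$. Vaughan's identity [5, Chapter 24] gives
$$\sum_{n\le N}\Lambda(n)f(n)\ll U+\log N\sum_{u\le U^2}\max_{y\le N}\Big|\sum_{n\le y,\ u\mid n}f(n)\Big|+\Big|\sum_{\substack{v,m>U\\vm\le N}}\Lambda(v)w_mf(vm)\Big|.$$
Here $|w_m|\le\operatorname{div}(m)$, the number of divisors of $m$.

In the middle term, use the trivial bound for $y\le N^{1/2}$ and (6.1) for larger $y$. This term is $O(N^{1-\delta_1\eta^2}\log^2N)$.

Split the last sum into $O(\log N)$ sums $S_V$ over $V<v\le2V$, where $V$ is an integer with $U\le V\le N/U$. By Cauchy–Schwarz in $m$,
$$|S_V|^2\ll\frac NV(\log N)^5\sum_{V<v,v'\le2V}\Big|\sum_{m\le N/\max(v,v')}F(vm)\overline{F(v'm)}\,e(\xi(v-v')m)\Big|.$$

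Apply Proposition 5.1 with $\sigma=\delta_1/5$, $G=\overline F$ and $n_0=0$. Let $\delta$ and $\mathcal B$ now refer to this application. The range of $m$ has length $\asymp N/V$, which exceeds $N^\sigma$. At most $V^2N^{-\delta}$ pairs $(v,v')$ are exceptional, and we bound their contribution trivially. The mean of $\rho$ over all pairs is
$$\ll\frac1N\sum_{n\in\mathcal B}\operatorname{div}(n)\ll N^{-\delta/2}.$$
Using concavity again, we obtain
$$|S_V|^2\ll N^2(\log N)^5\big(N^{-\delta}+N^{-\delta\eta^2}+N^{-\delta^2/2}\big).$$
Taking square roots and summing over $V$ proves (1.2). This completes the proof of Theorem 1.1. ∎

### Proofs of the corollaries

For Corollary 1.2, detect the congruence by $q^{-1}\sum_{i \bmod q}e\big(i(s(P(n))-\ell)/q\big)$. We have $(a-b)i/q\in\mathbb Z$ exactly when $q/q_0$ divides $i$. Since $s(P(n))\equiv bP(n)\pmod{q_0}$ for all large $n$, these $i$ give the main term. The other $i$ contribute $O(N^{1-\delta})$ by (1.1). For primes, use (1.2) and partial summation instead. A congruence condition on $n$ is detected by the factor $e(\xi n)$.

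For Corollary 1.3, take $P_j(x)=P(x+j-1)$ for $1\le j\le R$. All pairwise differences have degree $\deg P-1\ge1$, so any index may play the role of $1$ in Theorem 1.1. Thus (1.1) gives a power saving for every nontrivial character of $(\mathbb Z/q\mathbb Z)^R$. Each word of length $R$ therefore starts at $Nq^{-R}+O(N^{1-\delta})$ positions $n\le N$, where $\delta>0$ may depend on $R$.

Corollary 1.4 follows from Theorem 1.1 with $R=1$, partial summation and Weyl's criterion. ∎
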